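\documentclass[11pt, a4paper]{amsart}

\usepackage{amsfonts,amsmath,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{coro}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{rem}[theorem]{Remark}

\newcommand\CC{\mathbb{C}}
\newcommand\QQ{\mathbb{Q}}
\newcommand\KK{\mathbb{K}}
\renewcommand\AA{\mathbb{A}}
\newcommand\OO{\mathcal{O}}
\newcommand\VV{\mathcal{V}}
\newcommand\Cl{\mathcal{C}}
\newcommand\mm{\mathfrak{m}}
\DeclareMathOperator{\Hilb}{Hilb}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\ext}{ext}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\rad}{rad}

\numberwithin{equation}{section}

\title[The dimension of the Hilbert scheme]
{The dimension of the Hilbert scheme\\ of points on a threefold}
\author{Claude}
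\date{Autonomous unpublished manuscript}

\keywords{Hilbert scheme, ideal, colength, socle, compressed algebra, log canonical threshold}
\subjclass[2020]{(Primary) 14C05 (Secondary) 13D10, 13E10, 14B05}

\begin{document}

\begin{abstract}
We compute the exact dimension of the Hilbert scheme of $n$~points on a smooth complex threefold for all sufficiently large~$n$.
Up to rounding, it is a piecewise linear function of~$n$ with half-integer slopes, and it is asymptotic to $(3n/4)^{4/3}$.
It is attained by ideals lying between the $r$-th and the $(r+2)$-nd power of a maximal ideal.
\end{abstract}

\maketitle

\section{Introduction}

Let $X$ be a smooth complex quasi-projective threefold and let $\Hilb^n(X)$ be the Hilbert scheme of its subschemes of length~$n$.
Let $\OO=\CC[[x,y,z]]$, with maximal ideal~$\mm$, and let $D(n)$ be the dimension of the variety of ideals of colength~$n$ of~$\OO$.

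We determine $D(n)$ and $\dim\Hilb^n(X)$ for large~$n$. For $r\geq 0$ set
\[
s_r=\binom{r+2}{2},\qquad n_r=\binom{r+2}{3},\qquad b_r=\Big\lfloor \frac{r(r+2)}{4}\Big\rfloor,\qquad c_r=n_r+b_r .
\]
Given $n\geq 0$, let $r$ be defined by $c_r\leq n<c_{r+1}$. Write $n=n_r+b+2a$ with $b\in\{b_r,b_r+1\}$ and $a$ an integer, and put
\begin{equation}\label{def-G}
G(n)=b\,(s_r-b)+(r+2)\,a .
\end{equation}

\begin{theorem}\label{th-main}
For all sufficiently large~$n$ we have
\[
D(n)=G(n)\qquad\text{and}\qquad \dim\Hilb^n(X)=G(n)+3 .
\]
\end{theorem}

The proof is completed in Section~\ref{ssec-proof}. Some values of~$G$ are listed in Table~\ref{tableG}.

We record two consequences. The first gives the growth of the dimension.

\begin{coro}\label{cor-asymp}
Let $R=(6n)^{1/3}$ and let $\|R\|$ be the distance from~$R$ to the nearest integer. Then
\[
\dim\Hilb^n(X)=\frac{R^4}{16}+\Big(\frac1{12}-\frac{\|R\|^2}{8}\Big)R^2+O(R).
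\]
In particular $\dim\Hilb^n(X)\sim(3n/4)^{4/3}$.
\end{coro}

For a smooth surface the Hilbert scheme has dimension~$2n$, by Fogarty~\cite{Fo}. For threefolds the following was known.

(a) Iarrobino~\cite{Ia1} used the Grassmannians of ideals between $\mm^{r+1}$ and~$\mm^r$ to show that the dimension eventually exceeds~$3n$.
He later found a family of dimension~$235$ for $n=78$, see~\cite{Ia2}. Note that $G(78)+3=235$.

(b) Brian\c con and Iarrobino~\cite{BI} proved that the dimension has order of magnitude~$n^{4/3}$, and Sturmfels~\cite[Problem~2.4.c]{St} asked for better bounds.
Ramkumar and Sammartano~\cite{RS} obtained the upper bound $3.64\,n^{4/3}$ for large~$n$.
The theorem of Mackenzie and Rezaee~\cite{MR}, that $\mm^r$ has the largest tangent space in its Hilbert scheme, lowers the constant to $6^{4/3}/4+o(1)\approx 2.73$.
This is four times the constant of Corollary~\ref{cor-asymp}, and no uniform bound on tangent spaces can do better.

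(c) Giovenzana, Giovenzana, Graffeo and Lella~\cite{GGGL} introduced the \emph{$2$-step ideals}, which lie between $\mm^{r+2}$ and~$\mm^r$, and counted their parameters.
The inequality $D(n)\geq G(n)$ is an optimization of their count. Our contribution is the opposite inequality.

The second consequence concerns irreducible components. With the notation of~\eqref{def-G}, let $Z_n$ be the variety of ideals~$I$ with $\mm^{r+2}\subset I\subset\mm^r$ such that the Hilbert function of~$\OO/I$ equals $a+b$ in degree~$r$ and $a$ in degree~$r+1$.
Translations embed $\AA^3\times Z_n$ in $\Hilb^n(\AA^3)$.

\begin{coro}\label{cor-comp}
Let $n$ be sufficiently large.

(a) Every component of maximal dimension of $\Hilb^n(X)$ consists of subschemes supported at one point.

(b) The closure of every irreducible component of $\AA^3\times Z_n$ is an irreducible component of $\Hilb^n(\AA^3)$, of maximal dimension.
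\end{coro}

For $n=c_r$ and $n=c_r+1$ the variety $Z_n$ is one of Iarrobino's Grassmannians. Part~(b) thus describes components of $\Hilb^n(\AA^3)$ other than the smoothable one, as asked in~\cite[Problem~VII]{Je}.

\begin{rem}
Theorem~\ref{th-main} fails for small~$n$, since $\dim\Hilb^n(X)\geq 3n$, whereas $G(n)+3>3n$ first happens at $n=78$.
Our proof does not give an explicit threshold.
\end{rem}

To prove the upper bound we take a generic member of a largest family and remove points from it.
The slope $(r+2)/2$ of~$G$ comes from removing two points at a time along a generic line, which costs about $r+2$ parameters.
The main difficulty is that this move is not always available.

Section~\ref{sec-prelim} estimates the cost of removing a submodule, an arc or a plane section.
Section~\ref{sec-lower} gives the lower bound.
In Section~\ref{sec-order} we show that an ideal in a largest family has almost the largest possible order.
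In Section~\ref{sec-two} we remove two points at the exact cost and deduce the theorem.
Section~\ref{sec-coro} treats the corollaries.

\section{Preliminaries}\label{sec-prelim}

The letters $I$ and $J$ denote proper ideals of finite colength of~$\OO$.
We write $|N|$ for the dimension over~$\CC$ of a module~$N$ and $N^\vee$ for its linear dual. We write $\hom$ and $\ext^i$ for the dimensions of $\Hom_\OO$ and $\mathrm{Ext}^i_\OO$.
Thus $\mu(I)=\hom(I,\CC)$ is the number of generators of~$I$, and $\tau(I)=\hom(\CC,\OO/I)$ is the dimension of the socle of~$\OO/I$.
The order $\ord I$ is the largest~$k$ such that $I\subset\mm^k$.

Unless stated otherwise, $I$ has colength~$n$, and
\[
M=\OO/I,\qquad R=(6n)^{1/3}.
\]
We have $\ord I\leq R$. By the Hilbert--Burch theorem, an ideal of finite colength and of order~$k$ in two variables has at most $k+1$ generators and $k$~relations.

\subsection{Generic modifications}

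Ideals, modules of finite length (given by matrices) and maps between them are complex points of varieties defined over~$\QQ$.
For such objects $\alpha,\beta$, let $d(\alpha)$ be the transcendence degree of the field of definition of~$\alpha$, and let $d(\alpha/\beta)=d(\alpha,\beta)-d(\beta)$.
Then $D(n)$ is the maximum of~$d(I)$ over the ideals of colength~$n$.

A point of an irreducible variety is called \emph{generic} if it is generic over the field of definition of all objects introduced before it.
We use freely the symmetry of algebraic independence.

If $I\subset I'$, the long exact sequences show that $\hom(I,N)$ and $\hom(N,\OO/I)$ change by at most $3\,|I'/I|\,|N|$ when $I$ is replaced by~$I'$.
The next lemma is the usual dimension count on nested Hilbert schemes, as used for surfaces in~\cite{EL}.

\begin{lemma}\label{lem-hecke}
(a) Suppose that a generic map $\iota:N\to M$ is injective. Let $I'/I$ be its image and $\varphi:I'\to N$ the induced surjection. Then
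\[
d(I/N)+\hom(N,M)=d(I'/N)+d(\varphi/I',N)\leq d(I'/N)+\hom(I',N).
\]

(b) Suppose that a generic map $I\to N$ is surjective, with kernel~$I''$. Then
\[
d(I/N)+\hom(I,N)\leq d(I''/N)+\hom(N,\OO/I'').
\]
\end{lemma}

\begin{proof}
Given~$N$, the pairs $(I,\iota)$ and $(I',\varphi)$ determine each other. This gives~(a), and the same correspondence read backwards gives~(b).
\end{proof}

\subsection{Arcs}

An \emph{arc} is a local $\CC$-algebra map $\gamma:\OO\to\Lambda=\CC[[t]]$ with $\gamma(\mm)\neq0$.
Let $\ord_\gamma I$ be the order of $\gamma(I)\Lambda$. The \emph{multiplicity} of~$\gamma$ is $m=\ord_\gamma\mm$.
The module $\Lambda$ is free of rank~$m$ over the power series ring in one of the variables, so it has a Koszul resolution over~$\OO$ with ranks $m,2m,m$.
A \emph{lattice} is an $\OO$-submodule of finite colength of~$\Lambda$.

\begin{lemma}\label{lem-lattice}
Let $L$ be a lattice.

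(a) For $N$ of finite length, $|N\otimes L|\leq|N\otimes\Lambda|$ and $\ext^2(N,L)\leq\ext^2(N,\Lambda)$.

(b) We have $\hom(I,\Lambda/L)\leq m\,|\Lambda/L|+\ord_\gamma I+\hom(\Lambda,M)$.
\end{lemma}

\begin{proof}
(a) Choose $c$ with $t^c\Lambda\subset L$. The connected commutative group $(\Lambda/t^c)^\times$ acts on the projective variety of lattices containing~$t^c\Lambda$, and preserves their isomorphism classes.
By Borel's fixed point theorem the closure of the orbit of~$L$ contains an ideal of~$\Lambda$, which is isomorphic to~$\Lambda$. Both inequalities follow by semicontinuity.

(b) Since $\Hom(I,\Lambda)\cong\Lambda$, its image in $\Hom(I,\Lambda/L)$ has dimension at most $m\,|\Lambda/L|$.
The cokernel has dimension at most $\ext^1(I,L)=\ext^2(M,L)\leq\ext^2(M,\Lambda)$.
The alternating sum of the $\ext^i(M,\Lambda)$ vanishes. Moreover $\hom(M,\Lambda)=0$, $\ext^1(M,\Lambda)=\ord_\gamma I$, and by duality $\ext^3(M,\Lambda)=|M^\vee\otimes\Lambda|=\hom(\Lambda,M)$.
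\end{proof}

\begin{lemma}\label{lem-arc}
Let $\gamma$ be an arc given by polynomials, and let $\ell\geq1$ be the length of the image of a generic map $\iota:\Lambda\to M$. Then
\[
d(I/\gamma)\leq D(n-\ell)+\ord_\gamma I+4m\ell .
\]
\end{lemma}

\begin{proof}
Let $L$ be the kernel of~$\iota$ and $I'/I$ its image. The pair $(I,\iota)$ is determined by $I'$, $L$ and a map $I'\to\Lambda/L$.
The lattices of colength~$\ell$ form a variety of dimension at most~$m\ell$. Hence
\[
d(I/\gamma)+\hom(\Lambda,M)\leq D(n-\ell)+m\ell+\hom(I',\Lambda/L).
\]
Apply Lemma~\ref{lem-lattice}\,(b) to~$I'$, and use $\hom(\Lambda,\OO/I')\leq\hom(\Lambda,M)+\ext^1(\Lambda,I'/I)$ and $\ext^1(\Lambda,I'/I)\leq 2m\ell$.
\end{proof}

\subsection{Plane sections}\label{ssec-plane}

Let $z$ be a generic linear form, $S=\OO/(z)=\CC[[x,y]]$, and $I_0$ the image of~$I$ in~$S$. Put $V=(I:z)/I$ and $v=|V|=|S/I_0|$.
Multiplication by~$z$ gives an exact sequence of $S$-modules
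\begin{equation}\label{eq-V}
0\to V\to I/zI\to I_0\to0 .
\end{equation}

We use infinitely near points, for which see \cite{Ca} and \cite[Chap.~14]{HS}.
Let $P$ run over the origin~$O$ of $\Spec S$ and the points infinitely near to it.
Blowing up~$P$ creates a curve~$E_P$. Let $\ord_P$ be its valuation and $A_P$ its log discrepancy, that is, one plus the order of the Jacobian along~$E_P$.
Write $Q\succ P$ if $Q$ lies on~$E_P$ or on a strict transform of it.

Let $\rho_P$ and~$\kappa_P$ be the orders at~$P$ of the weak transforms of~$I_0$ and of the Fitting ideal $\mathrm{Fitt}_0(V^\vee)\subset S$. Both families satisfy the proximity inequalities, for instance $\kappa_P\geq\sum_{Q\succ P}\kappa_Q$. We have $\rho_O=\ord I$ and
\begin{equation}\label{eq-prox}
\ord_QI_0=\rho_Q+\sum_{Q\succ P}\ord_PI_0,\qquad A_Q-1=1+\sum_{Q\succ P}(A_P-1).
\end{equation}
Fitting ideals commute with base change. So if an arc in the plane $z=0$ has multiplicity~$m_P$ at~$P$, then
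\begin{equation}\label{eq-noether}
\hom(\Lambda,V)=|V^\vee\otimes\Lambda|=\sum_P m_P\,\kappa_P .
\end{equation}

\begin{lemma}\label{lem-slice}
We have $\sum_P\rho_P^2\leq2v$, $\sum_P\kappa_P\leq v$, and
\[
d(I)\leq D(n-v)+\sum_P\rho_P\,\kappa_P+3v .
\]
\end{lemma}

\begin{proof}
By the Hoskin--Deligne formula, $\sum\rho_P(\rho_P+1)/2$ is the colength of the integral closure of~$I_0$. This gives the first inequality.

Let $W=V^\vee$, let $\pi$ be the blow-up of~$O$, and let $W'$ be the largest subsheaf of finite length of~$\pi^*W$.
The quotient $\pi^*W/W'$ is pure of dimension one, so it locally has a square presentation. Hence $\mathrm{Fitt}_0(W')$ is the weak transform of $\mathrm{Fitt}_0(W)$.
In a generic chart $x=uy$, the sheaf $\pi^*W$ is the cokernel of the pencil $x-uy$ acting on~$W[u]$.
The length of its $\CC[u]$-torsion is at most the generic rank of the pencil, which is $|W|-\kappa_O$.
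So $|W'|\leq|W|-\kappa_O$, and the second inequality follows by induction on the length.

The ideal $I:z$ has colength $n-v$, and $d(I_0/z)\leq2v$. Given these two ideals, $I$ is determined by a lifting of $I_0\subset S$ to $\OO/z(I:z)$.
The liftings form a torsor under $\Hom(I_0,zM)\subset\Hom(I_0,V)$. It remains to bound $\hom(I_0,V)=|I_0\otimes W|$.
Let $f$ be a generic linear combination of generators of~$I_0$.
The module $I_0/fS$ has a filtration whose quotients are lattices on the branches of $f=0$, each branch appearing as often as it does in~$f$.
The curve $f=0$ has multiplicity~$\rho_P$ at each of the finitely many points~$P$ with $\kappa_P\neq0$.
By Lemma~\ref{lem-lattice}\,(a) and~\eqref{eq-noether} we get $|I_0\otimes W|\leq v+\sum\rho_P\kappa_P$.
\end{proof}

In part~(b) of the next lemma we compare a log canonical threshold with a colength by degenerating to a monomial ideal, as in~\cite{dFEM}.

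\begin{lemma}\label{lem-volume}
(a) We have $v\leq R^2$.

(b) For each $c<1$ there is $\lambda<1/2$ such that $\ord I\leq cR$ implies $\ord_PI_0\leq\lambda RA_P$ for all~$P$.

(c) Suppose that $n\to\infty$ and $\ord I=(1-o(1))R$. Let $h$ be a generic linear form, or the sum of an arbitrary non-zero linear form and a generic quadratic form. Then $|\OO/(I+(h))|=(1/2+o(1))R^2$.
\end{lemma}

\begin{proof}
Put $\rho=\ord I$. For $h$ as in~(c), let $I_k$ be the image of $I:h^k$ in $\OO/(h)$ and $v_k$ its colength, so that $n=\sum_k v_k$.
Let $q$ be any linear form in the first case and any quadratic form in the second.
Since $h$ is generic, the rank of~$h^{k+1}$ on~$M$ is locally constant as $h$ varies.
So if $h^{k+1}g\in I$, there is~$g'$ such that $(h+\epsilon q)^{k+1}(g+\epsilon g')$ vanishes in $M[\epsilon]/(\epsilon^2)$. Then $h^k((k+1)qg+hg')\in I$. Therefore
\begin{equation}\label{eq-borel}
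q\,I_{k+1}\subset I_k .
\end{equation}

Take $h=z$. Choose $x,y$ such that $x^\rho$ appears in an element of~$I_0$. A torus with weights $(p,p+1)$, $p$~large, degenerates $I_0$ to a monomial ideal~$\mathfrak a$ containing~$x^\rho$.
Let $m_i$ be the least~$j$ with $x^iy^j\in\mathfrak a$.
By~\eqref{eq-borel}, $v_k$ is at least the rank of~$y^k$ on~$S/I_0$, hence at least its rank on~$S/\mathfrak a$. Summing over~$k$ gives
\[
n\geq\frac12\sum_{i<\rho}m_i^2\geq\frac{v^2}{2\rho},
\]
which proves~(a).

Let $k_w$ be the order of~$\mathfrak a$ for the weights $(w,1)$, where $w>0$. Then $k_w\leq w\rho$. Also $m_i\geq k_w-wi$, whence $n\geq k_w^3/(6w)$.
The log canonical threshold does not increase under specialization~\cite{DK}, and for a monomial ideal it is computed by monomial valuations~\cite{Ho}. Hence
\[
\frac{\ord_PI_0}{A_P}\leq\sup_{w>0}\frac{k_w}{1+w}\leq R\,\sup_{w>0}\frac{\min(cw,w^{1/3})}{1+w}.
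\]
The last supremum is attained and is less than~$1/2$. This proves~(b).

In both cases of~(c) we have $\mm^2I_{k+1}\subset I_k$. As $I_{k+1}$ has order at most $\sqrt{2v_0}$, we get $v_k-v_{k+1}\leq2\sqrt{2v_0}+3\leq6\sqrt{v_0}$.
The numbers $a_k=v_k-\max(\rho-k,0)^2/2$ are non-negative and satisfy $a_k\geq a_0-6k\sqrt{v_0}$. Therefore
$a_0^2/(12\sqrt{v_0})\leq n-\rho^3/6=o(R^3)$.
Since $v_0\leq a_0+R^2$, this forces $a_0=o(R^2)$.
\end{proof}

\section{Families of $2$-step ideals}\label{sec-lower}

Set $g_r(h)=h(s_r-h)$. This is the dimension of the Grassmannian of ideals of colength $n_r+h$ between $\mm^{r+1}$ and~$\mm^r$.

\subsection{The function $G$}

\begin{lemma}\label{lem-G}
(a) If $c_r\leq n<c_{r+1}$, then $G(n+2)=G(n)+r+2$.

(b) For $r\geq2$ put $\Delta(h)=G(n_r+h)-g_r(h)$. Then $\Delta(b_r-1)\geq1$, and $\Delta(h)\geq2$ for $0\leq h\leq b_r-2$.

(c) We have $G(n+1)-G(n)=R/2+O(1)$. Hence $G(n)-G(n-\ell)$ is at least $R\ell/3$ for large~$n$ and $1\leq\ell\leq n$, and it equals $(1/2+o(1))R\ell$ if $\ell=o(n)$.
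\end{lemma}

\begin{proof}
One checks that $b_r+b_{r+1}=s_r-1$. If $a\in\{b_{r+1},b_{r+1}+1\}$, then $b=s_r-a$ lies in $\{b_r,b_r+1\}$, and
\[
n_{r+1}+a=n_r+b+2a,\qquad g_{r+1}(a)=g_r(b)+(r+2)a .
\]
So~\eqref{def-G} remains valid for $n=c_{r+1}$ and $n=c_{r+1}+1$, which gives~(a).
We have $\Delta(b_r)=\Delta(b_r+1)=0$, and (a) yields $\Delta(h-2)-\Delta(h)=r(r+2)+5-4h$ for $2\leq h\leq b_r+1$. This gives~(b).
Part~(c) follows from~(a) and from $G(c_r+1)-G(c_r)=s_r-2b_r-1=r/2+O(1)$.
\end{proof}

\subsection{The lower bound}

\begin{prop}\label{prop-lower}
The variety $Z_n$ is non-empty, and all its components have dimension at least~$G(n)$.
\end{prop}

\begin{proof}
Let $F_k$ be the space of forms of degree~$k$. From $n<c_{r+1}$ we get $a+b\leq s_r$.
Consider the pairs of subspaces $U\subset F_r$ and $U'\subset F_{r+1}$, of codimensions $a+b$ and~$a$, with $F_1U\subset U'$.
Such pairs exist. Indeed, let $U$ be spanned by all monomials except the $a+b$ lexicographically smallest ones, and $U'$ by all monomials except $z$~times the $a$ smallest ones.
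The pairs form the zero locus of a section of a vector bundle of rank $3a(s_r-a-b)$ on a product of two Grassmannians.

The variety $Z_n$ is a bundle over this locus with fibre $\Hom_\CC(U,F_{r+1}/U')$. So each of its components has dimension at least
\[
g_r(a+b)+g_{r+1}(a)-2a(s_r-a-b)=g_r(b)+(r+2)a .\qedhere
\]
\end{proof}

From now on we set
\[
e(n)=D(n)-G(n)\geq0 .
\]

\begin{lemma}\label{lem-window}
Let $I$ have colength $n_r+h$, and suppose that $I:\mm\subset\mm^r$.

(a) If $h\leq b_r$, then $d(I)\leq g_r(h)+e(c_r)$.

(b) Either $d(I)\leq g_r(h)$, or $D(n_r+h+1)\geq d(I)+s_r-2h+1$.
\end{lemma}

\begin{proof}
Let $I''$ be the kernel of a generic map $I\to\CC$. Then $I'':\mm\subset\mm^r$, and Lemma~\ref{lem-hecke}\,(b) gives $d(I'')\geq d(I)+\mu(I)-\tau(I)-1$.
Here $\mu(I)\geq s_r-h$ and $\tau(I)\leq h$. So $d(I'')-d(I)\geq g_r(h+1)-g_r(h)$, and (a) follows by iteration.

If $\mm^{r+1}\subset I$, then $d(I)\leq g_r(h)$. Otherwise the bounds on $\mu(I)$ and~$\tau(I)$ are both strict. This gives~(b).
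\end{proof}

\section{The order of an extremal ideal}\label{sec-order}

We consider sequences of integers $n\to\infty$ and sequences of objects attached to them, and we drop the index.
We fix a non-principal ultrafilter on the indices. All assertions, including the symbols $O(\cdot)$ and~$o(\cdot)$, are understood along this ultrafilter.
Let $\KK$ be the corresponding ultrapower of~$\CC$. It is an algebraically closed field.

Call the sequence \emph{extremal} if there is a constant~$C$ such that $e(n')\leq e(n)+C$ for all $n'\leq n$. This means that
\begin{equation}\label{eq-extremal}
D(n)-D(n-\ell)\geq G(n)-G(n-\ell)-C\qquad(1\leq\ell\leq n).
\end{equation}
Until the end of Section~\ref{ssec-small} we fix an extremal sequence and ideals~$I$ of colength~$n$ with $d(I)=D(n)$. We keep the notation of Section~\ref{ssec-plane}.

\begin{theorem}\label{th-order}
We have $\ord I=(1-o(1))R$ and $\kappa_O\geq(1/4-o(1))R^2$.
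\end{theorem}

The proof, in Section~\ref{ssec-pf-order}, removes a plane section. We first need to control the module~$V$.

\subsection{First properties}

\begin{lemma}\label{lem-first}
(a) Let $\gamma$ be an arc given by polynomials of bounded degree, with $\ord_\gamma I=O(R)$. Then the image of any map $\Lambda\to M$ has length at most $2\ord_\gamma I/R+o(1)$.

(b) If $N$ has bounded length and embeds in~$M$, then $\hom(N,M)\leq\hom(I,N)+O(1)$.

(c) If $N$ has bounded length and is a quotient of~$I$, then $\hom(I,N)\leq\hom(N,M)+O(R)$.
\end{lemma}

\begin{proof}
(a) The generic image has the largest length, say~$\ell$. Lemma~\ref{lem-arc} and~\eqref{eq-extremal} give $G(n)-G(n-\ell)\leq\ord_\gamma I+O(\ell)$. By Lemma~\ref{lem-G}\,(c), $\ell$ is bounded and satisfies the stated inequality.

(b) This follows from Lemma~\ref{lem-hecke}\,(a) and~\eqref{eq-extremal}.

(c) Apply Lemma~\ref{lem-arc} to any ideal of large colength~$k$ and to a generic line. It gives $e(k)\leq\max_{k'<k}e(k')+(6k)^{1/3}$.
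Hence $D(n+|N|)\leq D(n)+O(R)$, and we conclude by Lemma~\ref{lem-hecke}\,(b).
\end{proof}

\subsection{Direct summands of a plane section}

\begin{prop}\label{prop-summand}
An indecomposable $S$-module~$N$ of bounded length occurs in~$V$ as a direct summand with multiplicity~$O(R)$.
\end{prop}

\begin{proof}
Suppose not. The map $V\to I/zI$ of~\eqref{eq-V} defines, by composition, a pairing
\begin{equation}\label{eq-pairing}
\Hom(I,N)\times\Hom(N,M)\to\End(N)/\rad=\CC .
\end{equation}
As $I_0$ has $O(R)$ relations, $\Hom(I,N)\to\Hom(V,N)$ has a cokernel of dimension~$O(R)$. So the rank of~\eqref{eq-pairing} is not~$O(R)$.

We construct modules $N_1=N,N_2,N_4,\ldots$ such that $N_k$ is free over $\CC[z]/(z^k)$ and $N_{2k}/z^kN_{2k}=N_k$.
Thus $N$ is both the quotient $N_k/zN_k$ and the submodule $z^{k-1}N_k$. We also require that the maps
\begin{equation}\label{eq-good}
\Hom(I,N_k)\to\Hom(I,N),\qquad\Hom(N_k,M)\to\Hom(N,M)
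\end{equation}
have cokernels of dimension~$O(R)$, for each fixed~$k$.

Assume that $N_k$ is given. Take generic maps $\iota:N_k\to M$ and $\psi:I\to N_k$. Their images under~\eqref{eq-good} pair to an automorphism of~$N$. In particular $\iota$ is injective and $\psi$ is surjective.
Let $I'/I$ be the image of~$\iota$, and set $N_{2k}=I'/\ker\psi$. This is an extension of~$N_k$ by~$N_k$. On it $z^{2k-1}$ induces the above automorphism of~$N$, so it is free over $\CC[z]/(z^{2k})$.

Let $\varphi:I'\to N_k$ be the surjection induced by~$\iota$. Lemma~\ref{lem-hecke}\,(b), applied to~$I'$, gives
\[
d(I')+\hom(I',N_k)\leq D(n)+\hom(N_k,M)+O(1).
\]
Since $d(I)=D(n)$, the equality in Lemma~\ref{lem-hecke}\,(a) then gives $d(\varphi/I')\geq\hom(I',N_k)-O(1)$.
Now $\varphi$ lies in the image of $\Hom(I',N_{2k})\to\Hom(I',N_k)$. This image is a linear subspace defined over~$I'$ and boundedly many further parameters, so its codimension is bounded. Hence
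\[
\hom(I,N_{2k})\geq2\hom(I,N_k)-O(1).
\]
This gives the first condition~\eqref{eq-good} for~$2k$. It also follows that a generic map $I\to N_{2k}$ is onto~$N$, hence surjective. By Lemma~\ref{lem-first}\,(c) and~(b),
\[
\hom(N_{2k},M)\geq2\hom(I,N_k)-O(R)\geq2\hom(N_k,M)-O(R),
\]
which gives the second condition. The construction is complete, and every~$N_k$ embeds in~$M$.

We now find an arc that violates Lemma~\ref{lem-first}\,(a). Put $p=|N|$ and $m=p!$.
The limit of the~$N_k$ is a free $\KK[[z]]$-module of rank~$p$, with commuting operators $x,y$ that are nilpotent modulo~$z$.
By Puiseux's theorem they become simultaneously triangular after the substitution $z=t^m$.
Hence, for fixed~$k$, the module $N_k^{\oplus m}$ has a filtration with $p$~quotients of the form $\Lambda/t^{mk}\Lambda$, each given by an arc $(x(t),y(t),t^m)$. We may take $x(t),y(t)$ of degree less than~$mk$.

As $z^{k-1}$ does not kill $\Hom(N_k,M)$, one of these quotients has a map to~$M$ whose image has length at least~$k/p$. This quotient does not change if its arc is replaced by
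\[
\gamma=(x(t)+\alpha t^{mk},\ y(t)+\beta t^{mk},\ t^m)
\]
with $\alpha,\beta$ generic. Let $q=\lceil Rk^{-1/3}\rceil$. Since $kq^3>n$, the ideal~$I$ contains a non-zero polynomial~$f$ of degree less than~$q$ in each of $x,y$ and less than~$kq$ in~$z$.
The terms of~$\gamma(f)$ of highest degree in $(\alpha,\beta)$ show that $\ord_\gamma I\leq3mkq$.
Lemma~\ref{lem-first}\,(a) now gives $k/p\leq6mk^{2/3}+o(1)$, which is false for large~$k$.
\end{proof}

\subsection{A lower bound for the length of a plane section}

A \emph{cluster} is a finite set~$\Cl$ of points $P$ that contains~$O$ and contains the predecessors of each of its points.
Its \emph{nodes} are the intersection points of the exceptional curves on the surface obtained by blowing up all points of~$\Cl$. For $P\in\Cl$ put
\[
\varepsilon_P=\kappa_P-\sum_{Q\in\Cl,\ Q\succ P}\kappa_Q\geq0 .
\]

\begin{prop}\label{prop-length}
Suppose that $\ord_PI_0\leq\lambda RA_P$ for all~$P$, where $\lambda<1/2$ is a constant. For any cluster~$\Cl$ of bounded cardinality,
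\[
\sum_{P\in\Cl}(\kappa_P+\varepsilon_P)\leq v+\sum_{Q\ \mathrm{node}}\kappa_Q+o(R^2).
\]
\end{prop}

To discard small errors we work in the following category~$\VV$. Its objects are the sequences of vector spaces of dimension~$O(R^2)$. Its morphisms are the sequences of linear maps, modulo those of rank~$o(R^2)$.
It is a $\KK$-linear abelian category. Kernels and cokernels are computed termwise, and all short exact sequences split.
Dimensions in~$\VV$ are taken up to~$o(R^2)$.

If a polynomial ring over~$\KK$ acts on an object~$W$, and $N$ is a finitely generated module over that ring, then a presentation of~$N$ defines an object $\Hom(N,W)$.
For $N$ of finite length we put $\Hom(W,N)=\Hom(N^\vee,W^\vee)$. For $W=V$ these objects are the sequences of ordinary spaces of homomorphisms.

\begin{proof}[Proof of Proposition~\ref{prop-length}]
List $\Cl$ as $P_1=O,P_2,\ldots,P_k$, each point coming after its predecessors. Define affine planes~$U_i$, starting with $U_0=\Spec\KK[x,y]$.
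Choose affine coordinates $x_i,y_i$ on~$U_{i-1}$, centred at~$P_i$, with $y_i$ generic, and put $U_i=\Spec\KK[y_i,x_i/y_i]$.
This is a chart of the $i$-th blow-up. By genericity these charts contain all the points of~$\Cl$ and all the nodes.

We construct objects~$V_i$ of~$\VV$ with an action of~$\KK[U_i]$, starting with $V_0=V$. Let $K_i$ be the kernel of~$y_i$ on~$V_{i-1}$. We claim that
\begin{itemize}
\item[(i)] $x_iK_i=0$ and $\dim K_i=\kappa_{P_i}$;
\item[(ii)] $x_iV_{i-1}\subset y_iV_{i-1}$;
\item[(iii)] $K_i\subset y_iV_{i-1}$.
\end{itemize}
By (i) and~(ii), the function $x_i/y_i$ acts on
\[
V_i=V_{i-1}/K_i\cong y_iV_{i-1}.
\]
We assume the claim for $i<j$ and prove it for~$j$.

\smallskip
\emph{Step 1: an exact sequence.}
Let $\KK[t]$, with $t=x_j$, be the coordinate ring of the line $y_j=0$ in~$U_{j-1}$. For $i<j$ it is a module over~$\KK[U_i]$, and it is free over~$\KK[y_i]$.
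A homomorphism $\KK[t]\to V_{i-1}$ induces one to~$V_i$. Conversely, a homomorphism to~$V_i$ has a $\KK[y_i]$-linear lift, and any such lift is $x_i$-linear.
The lift kills the ideal $(y_ia)$ if and only if the original map kills~$(a)$. So for every $a\in\KK[t]$, including $a=0$, the sequence
\begin{equation}\label{eq-transfer}
0\to\Hom_\KK(\KK[t]/(y_i),K_i)\to\Hom(\KK[t]/(y_ia),V_{i-1})\to\Hom(\KK[t]/(a),V_i)\to0
\end{equation}
is exact. Conditions (i) and~(ii) together are self-dual, so the same holds for the duals~$V_i^\vee$.
Put $H=\Hom(\KK[t],V)$. Taking $a=0$ we obtain
\begin{equation}\label{eq-K}
K_j=\Hom(\KK[t],V_{j-1})\cong y_1\cdots y_{j-1}H .
\end{equation}

\emph{Step 2: proof of} (i).
The module $H$ is the direct sum of the modules $H_\gamma=\Hom(\Lambda,V)$, where $\gamma$ runs over the germs of the line at its points lying over~$O$.
Each such germ lifts to an arc that crosses some~$E_P$ transversally at a generic point, with $P=P_j$ for the germ at $t=0$.
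So $\ord_\gamma I=\ord_PI_0\leq\lambda RA_P$. By Lemma~\ref{lem-first}\,(a), every element of~$H_\gamma$ has an image of length less than~$A_P$. In particular $H_\gamma$ is a $\Lambda$-module of bounded exponent.

Suppose that $H_\gamma$ has at least~$c$ cyclic summands of length at least~$c$. Evaluation at~$1$ is injective on the socle of the $\Lambda$-module~$H_\gamma$.
Hence evaluation at any element of~$\Lambda$ of order less than~$c$ has rank at least~$c$.
By a dimension count, a generic element of~$H_\gamma$ is injective on the polynomials of degree less than~$c$ in the local parameter.
The same holds for a generic element killed by the $c$-th power of the local parameter.

Taking $c=A_P$, we see that $H_\gamma$ has only boundedly many summands of length at least~$A_P$.
Now $y_1\cdots y_{j-1}$ is the Jacobian of $U_{j-1}\to U_0$, up to a constant. So $t\,y_1\cdots y_{j-1}$ has order $A_P-1$ along each~$\gamma$, and it kills~$H$ in~$\VV$. By~\eqref{eq-K} we get $x_jK_j=0$.

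Let $m_i$ be the order of~$y_i$ at $t=0$. By~\eqref{eq-noether} the $t$-primary part of~$H$ has dimension $\sum_{i<j}m_i\kappa_{P_i}+\kappa_{P_j}$.
By~\eqref{eq-transfer} it has dimension $\sum_{i<j}m_i\kappa_{P_i}+\dim K_j$. This proves~(i).

\smallskip
\emph{Step 3: proof of} (ii).
If $K_j=0$, then $y_j$ is invertible, and (ii) and~(iii) are clear. Assume $K_j\neq0$.
For $0\leq i<j$ let $L_i=\KK[t]/(t^{1+m_{i+1}+\cdots+m_{j-1}})$. Then $L_{j-1}$ is the residue field at~$P_j$, and $L_0$ has length $A_{P_j}-1$.
By~\eqref{eq-K}, the $t$-primary part of~$H$ has unboundedly many summands of at least that length. So $L_0$ embeds in~$V$, by Step~2.

Lemma~\ref{lem-first}\,(b) and~\eqref{eq-V} give $\dim\Hom(L_0,V)\leq\dim\Hom(V,L_0)$ in~$\VV$.
By the $t$-primary parts of~\eqref{eq-transfer} and of its dual version, passing from $i-1$ to~$i$ subtracts $m_i\kappa_{P_i}$ from both sides. We end with
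\[
\dim K_j\leq\dim V_{j-1}/(x_j,y_j)V_{j-1}.
\]
Since $\dim K_j=\dim V_{j-1}/y_jV_{j-1}$, this proves~(ii).

\smallskip
\emph{Step 4: proof of} (iii).
If (iii) fails, then (i) and~(ii) show that $V_{j-1}$ has a direct summand $Y\otimes L_{j-1}$, where $Y$ is a non-zero object of~$\VV$.
Lift the inclusion and the projection by means of~\eqref{eq-transfer} and its dual version.
We obtain maps $Y\otimes L_0\to V\to Y\otimes L_0$ whose composite induces an automorphism of $Y\otimes L_{j-1}$. So the composite is not nilpotent in~$\VV$.

These two maps are represented by ordinary homomorphisms of $S$-modules.
By Proposition~\ref{prop-summand} we have $V=V'\oplus V''$, where $|V'|=O(R)$ and $V''$ has no direct summand in common with~$L_0$.
So in~$\VV$ the composite equals a matrix with entries in $\rad\End(L_0)$. Such a matrix is nilpotent of bounded index. This contradiction proves the claim.

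\smallskip
\emph{Step 5: conclusion.}
We have $\dim V_k=v-\sum_{P\in\Cl}\kappa_P$. We follow the kernel of the equation~$f$ of an exceptional curve through the blow-ups.
When $E_{P_i}$ is created, $f=y_i$, and by~(iii) its kernel on~$V_i$ has dimension~$\kappa_{P_i}$.
If a later point~$P_j$ is not on the curve, then $f$ is invertible on~$K_j$, and the dimension of the kernel does not change.
If $P_j$ is on the curve, then $f=y_jf'$, where $f'$ defines the strict transform. The kernel of~$f$ on~$V_{j-1}$ is then the preimage of the kernel of~$f'$ on~$V_j$, so the dimension drops by~$\kappa_{P_j}$.

Thus the equation~$f_i$ of~$E_{P_i}$ on~$U_k$ has a kernel of dimension~$\varepsilon_{P_i}$ on~$V_k$.
The intersection of $\ker f_i$ with $\sum_{i'<i}\ker f_{i'}$ is killed by $f_i$ and by $f_1\cdots f_{i-1}$. These two functions generate the ideal of the set of nodes where $E_{P_i}$ meets an earlier curve.
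By~(i), applied to $\Cl\cup\{Q\}$, the part of~$V_k$ killed by the ideal of a node~$Q$ has dimension~$\kappa_Q$.
Hence $\sum_P\varepsilon_P\leq\dim V_k+\sum_Q\kappa_Q$.
\end{proof}

\subsection{Proof of Theorem~\ref{th-order}}\label{ssec-pf-order}

We have $v\leq R^2=o(n)$. So Lemma~\ref{lem-slice} and~\eqref{eq-extremal} give
\begin{equation}\label{eq-gain}
\sum_P\rho_P\,\kappa_P\geq(1/2-o(1))\,Rv .
\end{equation}
The left-hand side is at most $v\sqrt{2v}$, so $R^2=O(v)$.

Suppose that $\ord I\leq cR$ for a constant $c<1$, and take $\lambda$ from Lemma~\ref{lem-volume}\,(b). Fix $\theta>0$.
The origin and the points with $\rho_P\geq\theta R$ form a cluster, which is of bounded cardinality because $\sum\rho_P^2\leq2R^2$.
Enlarge it repeatedly by adding all its nodes. The successive sets of nodes are disjoint and $\sum\kappa_P\leq v$. So after at most $1/\theta$ rounds we reach a cluster~$\Cl$ whose nodes satisfy $\sum\kappa_Q\leq\theta v$.

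By~\eqref{eq-prox} and Proposition~\ref{prop-length},
\begin{align*}
\sum_{P\in\Cl}\rho_P\kappa_P=\sum_{P\in\Cl}\varepsilon_P\ord_PI_0
&\leq\lambda R\sum_{P\in\Cl}\varepsilon_PA_P\\
&=\lambda R\sum_{P\in\Cl}(\kappa_P+\varepsilon_P)\leq\lambda(1+\theta+o(1))Rv .
\end{align*}
The points outside~$\Cl$ contribute at most $\theta Rv$. For small~$\theta$ this contradicts~\eqref{eq-gain}. Hence $\ord I=(1-o(1))R$.

By Lemma~\ref{lem-volume}\,(c) we now have $2v=(1+o(1))R^2$. So $\rho_P=o(R)$ for all $P\neq O$, and \eqref{eq-gain} gives $\kappa_O\geq(1/2-o(1))v$. \qed

\section{Removing two points}\label{sec-two}

The upper bound in Theorem~\ref{th-main} rests on the following exact statement.

\begin{prop}\label{prop-two}
Consider an extremal sequence, and let $r$ satisfy $c_{r-1}\leq n\leq c_r+3$. Then one of the following holds:
\begin{itemize}
\item[(A)] $D(n)\leq D(n-2)+r+1$;
\item[(B)] there is an ideal~$I'$ of colength $n-2$ with $I':\mm\subset\mm^r$ and $D(n)\leq d(I')+r+2$.
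\end{itemize}
\end{prop}

We fix some notation for its proof. Put $\nu=R^2/2$, $J=I:\mm$ and $\tau=\tau(I)=|J/I|$. Let $B=(J:\mm)/J$.
Choose generic linear coordinates, and let $\gamma$ be the line $y=z=0$. For any ideal~$I'$ put
\[
H(I')=(I':(y,z))/I'=\Hom(\Lambda,\OO/I').
\]
By Theorem~\ref{th-order}, $\kappa=|H(I)|=\kappa_O$ is at least $(1/2-o(1))\nu$. By Lemma~\ref{lem-first}\,(a) we have $x^2H(I)=0$.
For the module $L=\OO/(x^2,y,z)$, which depends only on~$\gamma$, Lemma~\ref{lem-lattice}\,(b) reads
\begin{equation}\label{eq-L}
\hom(I',L)\leq2+\ord_\gamma I'+|H(I')| .
\end{equation}

Suppose that $H(I)\neq J/I$. Then a generic $w\in H(I)$ generates a copy of~$L$. Put
\[
I'=I+(w),\qquad\Pi=\{(yu,zu):u\in M\}\cap(\OO w)^2,\qquad\delta=|H(I')|-\kappa .
\]
Then $\delta=|\Pi|-2\leq2$. Since $w$ is generic in a space containing~$J/I$, we have $\ord_\gamma I'\leq\ord J$. Lemma~\ref{lem-hecke}\,(a) and~\eqref{eq-L} give
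\begin{equation}\label{eq-step}
D(n)\leq d(I'/\gamma)+\ord J+2+\delta .
\end{equation}
We must get rid of~$\delta$, and we must also treat the case $H(I)=J/I$.

We say that the socle is \emph{large} if $\tau\geq(1/2-o(1))\nu$, and \emph{small} otherwise. Observe that
\begin{equation}\label{eq-inherit}
H(I)=J/I\quad\Longrightarrow\quad\text{the socle is large and } H(J)=B .
\end{equation}
Indeed, in this case $\tau=\kappa$, and $(y,z)u\subset J$ implies $(y,z)xu\subset I$, hence $xu\in J$.

\subsection{Ideals with a large socle}

We begin with a lemma of linear algebra.

\begin{lemma}\label{lem-generic}
Let $F\times U\to T$ be a bilinear map of finite-dimensional spaces, with $|F|\leq3$. Let $U_0=\{u\in U:Fu=0\}$ and let $k\leq|T|$.
Suppose that $|U/U_0|\leq k|F|$, and that each non-zero element of~$F$ has a kernel of dimension at most $k-2$ on~$U$.
If $T'\subset T$ is generic of codimension~$k$, then $Fu\subset T'$ only for $u\in U_0$.
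\end{lemma}

\begin{proof}
Consider the projective space of $U/U_0$. The points with $|Fu|=|F|$ form a set of dimension less than~$k|F|$, and each imposes $k|F|$ conditions on~$T'$.
The other points form a set of dimension less than~$k$, and each imposes at least $k$ conditions.
\end{proof}

Let $I[k]$ denote a generic ideal between $\mm J$ and~$J$ with $|J/I[k]|=k$.

\begin{lemma}\label{lem-large}
Suppose that the socle is large.

(a) The numbers $2\tau$, $\mu(J)$, $|B|$ and $|H(J)|$ all equal $(1+o(1))\nu$. Multiplication by any non-zero linear form, as a map $B\to J/\mm J$, has a kernel of dimension~$o(\nu)$, uniformly in the form.

(b) For $k=\tau+O(1)$ we have $I[k]:\mm=J$ and $d(I[k])=d(J)+k(\mu(J)-k)$. Moreover $I$ is generic over~$J$, so that we may take $I[\tau]=I$.
\end{lemma}

\begin{proof}
(a) The map $z:J/I\to I/\mm I$ factors through $V/\mm V$. Its rank is therefore at most the multiplicity of~$\CC$ as a summand of~$V$, which is $O(R)$ by Proposition~\ref{prop-summand}.
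As $z$ is generic, the same bound holds for all linear forms. So $|\mm J/\mm I|=O(R)$. With Lemma~\ref{lem-first}\,(b) this gives
\[
\mu(J)=\tau+\mu(I)-O(R)\geq2\tau-O(R)\geq(1-o(1))\nu .
\]

Lemma~\ref{lem-volume}\,(c) applies to~$J$. For $h$ as in that lemma, consider multiplication by~$h$ as a map $(J:h)/J\to J/\mm J$.
Its source has dimension $(1+o(1))\nu$. Its cokernel counts the generators of the image of~$J$ in~$\OO/(h)$, so it has dimension~$O(R)$.
Hence $\mu(J)$ and~$2\tau$ equal $(1+o(1))\nu$, and the kernel has dimension~$o(\nu)$.

On~$B$ this map depends only on the linear part of~$h$, which proves the last assertion of~(a).
For $h=z$ the kernel contains $\mm\cdot((J:z)/J)$. So the socle~$B$ has codimension~$o(\nu)$ in $(J:z)/J$, and $H(J)$ lies between the two.

(b) If $\mm u\subset\mm J$, then $\mm u\subset I$, so $u\in J$. Lemma~\ref{lem-generic}, with $U=B$ and $F$ the space of linear forms, now gives $I[k]:\mm=J$.
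The formula for $d(I[k])$ follows. Finally $d(I)=D(n)\geq d(I[\tau])$, so $I$ is generic over~$J$.
\end{proof}

\begin{lemma}\label{lem-J}
If the socle is large and $H(J)=B$, then $D(n)\leq D(n-2)+\ord(J:\mm)+2$.
\end{lemma}

\begin{proof}
Let $g\in B$ be generic and put $J'=J+(g)$. Then $\ord J'=\ord(J:\mm)$, and $\gamma$ is generic over $(J,g)$.
By Lemma~\ref{lem-large}\,(a), the elements $xg,yg,zg$ are independent in $J/\mm J$. So $\mu(J')=\mu(J)-2$.
If $yu\equiv\alpha g$ and $zu\equiv\beta g$ modulo~$J$, then $(\alpha z-\beta y)g\in\mm J$, so $\alpha=\beta=0$. Hence $H(J')=B/\CC g$, and this is also the socle of~$\OO/J'$.

Let $\varphi:J'\to\CC$ be the map with kernel~$J$ and $\varphi(g)=1$. Choose a map $J\to\CC$ that kills $yg$ and~$zg$ but not~$xg$. The quotient of~$J'$ by its kernel is~$L$.
So $\varphi$ lies in the image of $\Hom(J',L)\to\Hom(J',\CC)$, which has dimension $\hom(J',L)-\mu(J')$. By Lemma~\ref{lem-hecke}\,(a) and~\eqref{eq-L},
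\begin{equation}\label{eq-J}
d(J)+|B|\leq d(J')+2+\ord J'+(|B|-1)-(\mu(J)-2).
\end{equation}

We claim that $\mm u\subset\mm J'$ implies $u\in J'$. Such a~$u$ lies in $J:\mm$, and there is an endomorphism~$\eta$ of the space of linear forms with $\xi u\equiv\eta(\xi)g$ modulo~$\mm J$ for all~$\xi$.
After subtracting a multiple of~$g$ from~$u$, we may assume that $\eta$ is not injective.
If $\eta\neq0$, there are non-zero linear forms with $\xi u\equiv0$ and $\xi'u\equiv\xi''g$. By Lemma~\ref{lem-large}\,(a) this confines~$g$ to a subvariety of~$B$ of dimension~$o(\nu)$, defined over~$J$, which is impossible.
So $\eta=0$ and $u\in J$. This proves the claim.

Let $I''$ be a generic ideal between $\mm J'$ and~$J'$ with $|J'/I''|=\tau-1$. It has colength $n-2$.
Non-zero linear forms still have kernels of dimension~$o(\nu)$ as maps $B/\CC g\to J'/\mm J'$. So the claim and Lemma~\ref{lem-generic} give $I'':\mm=J'$. Hence
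\[
D(n-2)\geq d(I'')=d(J')+(\tau-1)(\mu(J)-\tau-1).
\]
As $D(n)=d(J)+\tau(\mu(J)-\tau)$, we get $D(n)-D(n-2)\leq d(J)-d(J')+\mu(J)-1$. By~\eqref{eq-J} this is at most $\ord J'+2$.
\end{proof}

\begin{coro}\label{cor-up}
For every extremal sequence, $e(n+1)\leq e(n)+O(1)$.
\end{coro}

\begin{proof}
By \eqref{eq-step}, \eqref{eq-inherit} and Lemma~\ref{lem-J}, every extremal sequence satisfies $D(n)\leq D(n-2)+R+4$, that is, $e(n)\leq e(n-2)+O(1)$.
If $e(n+1)-e(n)$ tended to~$+\infty$, the sequence $n+1$ would be extremal. Then $e(n+1)\leq e(n-1)+O(1)\leq e(n)+O(1)$, a contradiction.
\end{proof}

\begin{lemma}\label{lem-mixed}
Suppose that the socle is large and $H(J)\neq B$. Then $H(I)\neq J/I$ and $\delta\leq0$. If moreover $J\subset\mm^r$, then $I':\mm\subset\mm^r$.
\end{lemma}

\begin{proof}
The first assertion follows from~\eqref{eq-inherit}. Put $K=H(J)$, and let $K_0$ be the common kernel of $y,z:K\to J/\mm J$. For $k=\tau+O(1)$ put
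\[
K[k]=\{u\in K:yu,zu\in I[k]\}=(I[k]:(y,z))/J .
\]
As $|K/B|=o(\nu)$, each non-zero combination of $y$ and~$z$ has a kernel of dimension~$o(\nu)$ on~$K$.

We claim that $|K/K_0|\leq2k$ for $k=\tau-1$. Suppose not. Then $K[k]\not\subset B$. This is clear if $K_0\not\subset B$. Otherwise $K[k]/K_0$ has dimension at least $|K/K_0|-2k$, while by Lemma~\ref{lem-generic} its intersection with $B/K_0$ has dimension at most $\max(0,|B/K_0|-2k)$.

So there is $u\in H(I[k])$ such that $xu$ is not in the socle $J/I[k]$. As $xu$ is killed by $y$ and~$z$, we have $x^2u\neq0$. Lemma~\ref{lem-arc} gives
\[
d(I[\tau-1])\leq D(n-1-\ell)+R+4\ell\qquad\text{for some }\ell\geq3 .
\]
On the other hand, by Lemma~\ref{lem-large}\,(b) and Corollary~\ref{cor-up},
\[
d(I[\tau-1])=2D(n)-d(I[\tau+1])-2\geq D(n)-R/2-O(1).
\]
Thus $D(n)-D(n-1-\ell)\leq3R/2+O(\ell)$. This contradicts \eqref{eq-extremal} and Lemma~\ref{lem-G}\,(c), and the claim follows.

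By Lemma~\ref{lem-generic} we now have $K[\tau-1]=K[\tau]=K_0$. We may take $I[\tau-1]=I+(u_0)$ with $u_0$ generic in~$J/I$.
So no non-zero element of $(\CC u_0)^2\subset M^2$ has the form $(yu,zu)$.
This is an open condition on a non-zero element $u_0$ of~$H(I)$, so it holds for~$w$. Hence $|\Pi|\leq2$ and $\delta\leq0$.

Suppose that $J\subset\mm^r$. If $u\in I:(y,z)$, then $yu\in\mm J\subset\mm^{r+1}$, so $u\in\mm^r$. Thus $w$ lies in the kernel of $(y,z):\mm^r/I\to(\mm^r/I)^2$.
Since the line is generic, $w$ deforms to first order inside this kernel when $y$ is replaced by $y-\epsilon x$, or $z$ by $z-\epsilon x$. This gives $w',w''\in\mm^r/I$ with
\[
(yw',zw')=(xw,0),\qquad(yw'',zw'')=(0,xw).
\]
These two pairs span~$\Pi$. So $I':(y,z)$ is spanned by $I:(y,z)$, $w'$ and~$w''$, and it lies in~$\mm^r$.
\end{proof}

\subsection{Ideals with a small socle}\label{ssec-small}

\begin{lemma}\label{lem-small}
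If the socle is small, then $D(n)\leq D(n-2)+\ord J+2$.
\end{lemma}

\begin{proof}
Let $y'$ be either $y$ or another generic linear form. We first show that
\begin{equation}\label{eq-not}
H(I)\not\subset y'V .
\end{equation}
Here $H(I)$ is the kernel of~$y$ on~$V$, and $|y'V|=v-\kappa\leq\kappa+o(\nu)$.
If \eqref{eq-not} fails, then $yy'$ has rank~$o(\nu)$ on~$V$. By semicontinuity so does the square of every linear form, hence so does every quadratic form.
Then every linear form has rank~$o(\nu)$ on $H(I)\subset y'V$. This gives $\tau\geq\kappa-o(\nu)$, contrary to the hypothesis.

By~\eqref{eq-inherit} we may use~\eqref{eq-step}. As $w$ is generic, \eqref{eq-not} with $y'=y$ shows that $(w,0)\notin\Pi$. So $\delta\leq1$, and it remains to treat the case $\delta=1$.

Let $\gamma'$ be a second generic line. We may assume that $z=0$ is the plane spanned by $\gamma$ and~$\gamma'$, and that $\gamma'$ is given by $y'=z=0$. Let $H_i$ denote Koszul homology with respect to~$(y',z)$. In the exact sequence
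\[
0\to H_2(L)\to H_2(M)\to H_2(\OO/I')\to H_1(L)
\]
the terms $H_2(L)$, $H_2(M)$ and~$H_1(L)$ have dimensions $1$, $\kappa$ and~$2$.
The last map is not surjective, since otherwise $w$ would lie in~$y'V$, against~\eqref{eq-not}.
Hence $|H_2(\OO/I')|\leq\kappa<|H(I')|$.

So $\gamma$ is not generic over~$I'$. By symmetry, $d(I'/\gamma)\leq d(I')-1$. This compensates for~$\delta$ in~\eqref{eq-step}.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop-two}]
We have $\ord J\leq r$, because $n<n_{r+1}$. If $\ord J<r$, then (A) follows from Lemma~\ref{lem-J}, from Lemma~\ref{lem-mixed} and~\eqref{eq-step}, or from Lemma~\ref{lem-small}.

Suppose that $J\subset\mm^r$, and put $h=n-n_r\leq(1/2+o(1))\nu$. Then $\mu(I)\geq s_r-h\geq(1/2-o(1))\nu$. By Lemma~\ref{lem-first}\,(c) the socle is large.
If $H(J)\neq B$, then (B) follows from Lemma~\ref{lem-mixed} and~\eqref{eq-step}.

Finally let $H(J)=B$. Since $|\mm^r/J|=h-\tau=o(\nu)$, some non-zero form~$f$ of degree $r-1$ satisfies $\mm f\subset J$. So $\ord(J:\mm)<r$, and (A) follows from Lemma~\ref{lem-J}.
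\end{proof}

\subsection{Proof of Theorem~\ref{th-main}}\label{ssec-proof}

Consider an extremal sequence, and define~$r$ by $c_{r-1}+2\leq n\leq c_r+1$. Then $G(n)=G(n-2)+r+1$.
In case~(A) we get $e(n)\leq e(n-2)$. In case~(B), write $n-2=n_r+h$ with $0\leq h\leq b_r-1$. Lemma~\ref{lem-window}\,(a) gives $e(n)\leq e(c_r)+1-\Delta(h)$.
By Lemma~\ref{lem-G}\,(b), we have in all cases
\begin{equation}\label{eq-three}
e(n)\leq e(n-2),\quad\text{or}\quad e(n)\leq e(n-1),\quad\text{or}\quad e(n)<e(c_r).
\end{equation}

\emph{The function $e$ is bounded.} Suppose not. Then for infinitely many~$r$, the first integer~$n$ at which $e$ attains its maximum on $[0,c_r+1]$ is at least $c_{r-1}+2$.
These integers form an extremal sequence that violates~\eqref{eq-three}.

It follows that every sequence is extremal. So Proposition~\ref{prop-two} and~\eqref{eq-three} hold for all sufficiently large~$n$.

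\emph{The function $e$ is eventually zero.} Let $\bar e=\limsup e(n)$. Then $e(n)\leq\bar e$ for large~$n$, with equality infinitely often.
If $n$ is large and $e(n)=\bar e$, then by~\eqref{eq-three} one of $e(n-1)$ and $e(n-2)$ equals~$\bar e$. So $e$ takes the value~$\bar e$ on at least one of any two consecutive large integers.

Take $r$ large and odd, and $n\in\{c_r+2,c_r+3\}$ with $e(n)=\bar e$. Now $G(n)=G(n-2)+r+2$, so (A) would give $e(n-2)>\bar e$. Hence (B) holds. Writing $n-2=n_r+h$ with $h\in\{b_r,b_r+1\}$, we get
\[
d(I')\geq G(n-2)+\bar e=g_r(h)+\bar e .
\]
If $\bar e>0$, then Lemma~\ref{lem-window}\,(b) gives
\[
e(n-1)\geq\bar e+(s_r-2h+1)-\big(G(n-1)-G(n-2)\big).
\]
As $r$ is odd, $s_r-2b_r=(r+5)/2$. For $h=b_r$ the two brackets equal $(r+7)/2$ and $(r+3)/2$. For $h=b_r+1$ they equal $(r+3)/2$ and $(r+1)/2$.
In both cases $e(n-1)>\bar e$, which is impossible. So $\bar e=0$, that is, $D(n)=G(n)$ for large~$n$.

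\emph{Passage to $X$.} Stratify $\Hilb^n(X)$ by the lengths $k_1\geq k_2\geq\cdots$ of the connected components of a subscheme. The stratum of a partition has dimension $\sum_i(D(k_i)+3)$.
By Lemma~\ref{lem-G}\,(c) we have $G(k)\sim\frac38(6k)^{1/3}k$, and $\frac38\,2^{-1/3}<\frac3{10}$.
So for large~$n$ we have $D(k)+3\leq\frac3{10}Rk$ whenever $1\leq k\leq n/2$.

If $k_1\leq n/2$, the stratum has dimension at most $\frac3{10}Rn<G(n)$. If $k_1=n-\ell$ with $1\leq\ell<n/2$, it has dimension at most $G(n-\ell)+3+\frac3{10}R\ell<G(n)+3$.
Hence the stratum $k_1=n$ is strictly the largest, and its dimension is $G(n)+3$. \qed

\section{Proofs of the corollaries}\label{sec-coro}

\subsection{Proof of Corollary~\ref{cor-asymp}}

Put $p=r+2$. Substituting $a=(n-n_r-b)/2$ in~\eqref{def-G} gives
\[
G(n)=\frac{pn}2-\frac{p^2(p^2-4)}{48}-\Big(b-\frac{r(r+2)}4\Big)^2,
\]
where the last square is at most~$1$. Since $(6c_r)^{1/3}=p-1/2+O(1/p)$, we have $|p-R|=\|R\|+O(1/R)$.
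It remains to put $n=R^3/6$ and to expand at $p=R$. \qed

\subsection{Proof of Corollary~\ref{cor-comp}}

The subschemes supported at one point form a closed subset of $\Hilb^n(X)$. We saw in Section~\ref{ssec-proof} that its complement has dimension less than $G(n)+3$. This gives~(a).

By Proposition~\ref{prop-lower}, each component of $\AA^3\times Z_n$ has dimension at least $G(n)+3$. By Theorem~\ref{th-main} this is the dimension of $\Hilb^n(\AA^3)$, which gives~(b). \qed

\begin{table}[ht]
\caption{\emph{The function $G$ at its break points}}\label{tableG}
\renewcommand\arraystretch{1.25}
\[
\begin{array}{|c||c|c|c|c|c|c|c|c|}
\hline
r & 1 & 2 & 3 & 4 & 5 & 6 & 7 & 8\\
\hline\hline
c_r & 1 & 6 & 13 & 26 & 43 & 68 & 99 & 140\\
\hline
G(c_r) & 0 & 8 & 21 & 54 & 104 & 192 & 315 & 500\\
\hline
G(c_r+1) & 2 & 9 & 24 & 56 & 108 & 195 & 320 & 504\\
\hline
\end{array}
\]
\end{table}

\end{document}
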